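\documentclass[11pt]{amsart}
\usepackage{amssymb,enumitem}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{definition}
\newtheorem{auxremark}[equation]{Remark}
\newenvironment{remark}{\begin{auxremark}}{\hfill$\diamondsuit$\end{auxremark}}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\cU}{\mathcal U}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cI}{\mathcal I}
\newcommand{\cG}{\mathcal G}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}
\title[Quenches and hitting times.]{Hitting times and quenches in kinetically constrained models}
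\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A kinetically constrained model with vacancy density $q$, started from a Bernoulli measure of
density $q_0$, is expected to reach equilibrium exponentially fast whenever $q$ and $q_0$ exceed the
bootstrap percolation threshold. For general update families this is known when $q$ is close to $1$.
We prove it on the whole range of densities for every oriented family, the North-East model included,
and for every family under which some finite set of vacancies can empty arbitrarily large cubes.
As a consequence the conjecture holds for all one dimensional models.
\end{abstract}
\bigskip

\textit{Key words:} kinetically constrained models, hitting times, Lyapunov functions, local
Poincar\'e inequalities, relative entropy.
\medskip

\textit{MSC 2020:} 60K35, 82C22, 60J27, 39B62.

\section{Introduction.}

Kinetically constrained models (KCM) are Glauber dynamics, reversible for a Bernoulli measure, in
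which a site may be updated only if enough of its neighbours are empty. Their stationary behaviour is
now well understood (see \cite{CMRT} and the monograph \cite{Book}). Much less is known about a
\emph{quench}, where the dynamics with vacancy density $q$ is started from the Bernoulli measure of
another density $q_0$. One expects exponential convergence to equilibrium as soon as $q$ and $q_0$
both exceed the threshold $q_c$ of the associated bootstrap percolation (\cite[Section 3]{HT}, see
also \cite[Chapter 7]{Book}). We call this statement the quench conjecture.

In this paper we prove the conjecture for all models in dimension one. In any dimension we prove it
for two classes of update families: the oriented ones, and those that we call spreading. We do not
settle it for every family (see Remark \ref{remlimits}).

On the lattice, the whole range of densities has been covered for the East model
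(\cite{CMST,Mar1}). The one spin facilitated model was treated for $q>1/2$ in \cite{BCMRT}, see also
\cite{MV}. Results for general families are perturbative: $q_0$ close to $q$ in dimension one
(\cite{CMST}), or $q$ close to $1$, first for supercritical families (\cite{Mar2}) and then for all
families (\cite{HT}). A recent account of the problem is \cite{MST}. For oriented families the
whole regime $q>q_c$ is accessible in a box with empty boundary (\cite{CM}, and very recently
\cite{Chl,NE}). There the boundary is a permanent source of vacancies, which a quench does not provide.
\medskip

Our guide is the work of Cattiaux, Guillin and Zitt \cite{CGZ} on reversible diffusions. They turn a
Poincar\'e inequality into a deviation bound for occupation times, hence into exponential moments for
hitting times. These furnish a Lyapunov function, which gives back exponential convergence when it is
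combined with a local Poincar\'e inequality. Their deviation bound contains the $\mathbb L^2$ norm of
the initial density, and after a quench there is no density at all. We shall replace this bound by
local ones which survive in infinite volume.
\medskip

The main theorem is stated in Section \ref{secmain}, where we also show that a Lyapunov condition or
a hitting time estimate yields convergence. Section \ref{secor} deals with oriented families. In
Section \ref{secdev} we prove a deviation inequality that holds from every initial configuration. It
is applied to spreading families in Section \ref{secspread}. Models on the line and other examples
are collected in Section \ref{secex}.

\section{Quenches and hitting times.}\label{secmain}

\subsection{The main result}

We write $|x|$ for the sup norm and $Q_r=\{x\in\Z^d\,;\,|x|\le r\}$. A configuration is identified
with the set $\eta\subset\Z^d$ of its empty sites. Under $\pi^p$ the sites are empty independently
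with probability $p$. We fix $q\in(0,1)$ and set $\pi=\pi^q$.

An \emph{update family} $\cU$ is a finite non-empty family of non-empty subsets of
$Q_R\setminus\{0\}$, for some integer $R$. Let $c_x(\eta)=1$ if $x+U\subset\eta$ for some $U\in\cU$,
and $c_x(\eta)=0$ otherwise. Each site carries a Poisson clock of rate one, and each ring carries a
coin which shows ``empty'' with probability $q$. A ring at $x$ is \emph{legal} if $c_x=1$ at that
time, and then $x$ takes the value of the coin. This defines a $\pi$-reversible process $(\eta_t)$
with semigroup $P_t$ and generator
$$\cL f=\sum_x c_x\,(\pi_xf-f)\,,$$
where $\pi_B$ denotes integration with respect to $\pi$ over the sites of $B$. The time of the first
legal ring at $x$ is denoted by $\tau_x$.

Bootstrap percolation is defined by $\eta^{(0)}=\eta$ and
$\eta^{(n+1)}=\eta^{(n)}\cup\{x\,;\,c_x(\eta^{(n)})=1\}$. The \emph{closure} of $\eta$ is
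$[\eta]=\bigcup_n\eta^{(n)}$, and $q_c=\inf\{p\,;\,\pi^p(0\in[\eta])=1\}$.

Let $\nu$ be an initial law. For a cube $\Lambda$, let $\nu^\Lambda$ be the product of the marginal
of $\nu$ on $\Lambda$ and of the marginal of $\pi$ on $\Lambda^c$. We are interested in three
properties.

\begin{enumerate}
\item[(H1)] There is $\kappa\in(0,1)$ such that, for every large enough $j_0$, one can find events
$G_j$ and times $0<s_j\le 2^j/\kappa$, $j\ge j_0$, as follows.
\begin{enumerate}[label=(\alph*)]
\item $G_j$ depends only on the sites of $Q_{2^j/\kappa}$, $\pi(G_j^c)\le e^{-\kappa2^j}$, and
$$P_{s_j}\one_{G_j^c}\le\one_{G_{j+1}^c}+e^{-\kappa 2^j}.$$
\item $G_{j_0}$ does not depend on the state of the origin, and $0\in[\eta\setminus\{0\}]$ for all
$\eta\in G_{j_0}$.
\item $\P_{\nu^\Lambda}(\eta_u\notin x+G_j)\le u\,e^{-\kappa2^j}$ for all cubes $\Lambda$, all $x$
and all $u\ge2^j/\kappa$.
\end{enumerate}
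\item[(H2)] There is $\theta>0$ such that $\sup_x\E_\nu\left(e^{\theta\tau_x}\right)<+\infty$.
\item[(H3)] There are $C,c>0$ such that, for all $t$, the marginals of $\nu P_t$ and $\pi$ on $Q_t$
are at total variation distance at most $Ce^{-ct}$.
\end{enumerate}
Of course (H3) implies $|\E_\nu f(\eta_t)-\pi(f)|\le C_f\,e^{-ct}$ for every local function $f$.

\begin{definition}
The family $\cU$ is \emph{oriented} if there is a unit vector $\mathbf n$ such that
$x\cdot\mathbf n<0$ for all $x\in U\in\cU$. It is \emph{spreading} if the closure of some finite set
contains arbitrarily large cubes.
\end{definition}

\begin{theorem}\label{thmmain}
Let $d\ge1$ and $q\in(0,1)$.
\begin{enumerate}
\item For every family, (H1) $\Rightarrow$ (H3). For oriented families, (H2) $\Rightarrow$ (H3).
\item If $\cU$ is oriented, $q>q_c$ and $\nu=\pi^{q_0}$ with $q_0>q_c$, then (H2) holds.
\item If $\cU$ is spreading and $\nu$ stochastically dominates $\pi^{q_0}$ for some $q_0>0$, then
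(H1) holds.
\end{enumerate}
In particular the quench conjecture is true for all oriented families and all spreading families.
\end{theorem}

\begin{remark}[Lyapunov functions]
Put $W_j=e^{\kappa2^{j-1}}\one_{G_j^c}$. The inequality in (a) reads
$P_{s_j}W_j\le e^{-\kappa2^{j-1}}(W_{j+1}+1)$. It is thus a drift condition for $\sum_jW_j$, written
scale by scale. Condition (b) will supply the local Poincar\'e inequality. The idea of deducing
convergence of a KCM from a Lyapunov bound on the distance to the vacancies appears in \cite{BCMRT}.
\end{remark}

\begin{remark}[Scope]\label{remlimits}
The condition on $q_0$ is needed: for $q_0<q_c$ some sites remain occupied forever. The theorem says
nothing about families that are neither oriented nor spreading. These include the critical families,
and the non-oriented supercritical ones for which the closure of every finite set stays in a slab.
Our constants are far from optimal.
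\end{remark}

\subsection{Proof of the first statement}

Unless otherwise stated, $C$ and $c$ are positive constants which may depend on $\cU$, $q$, $q_0$ and
$\kappa$, and may change from line to line. Set $\Var_Bg=\pi_B(g^2)-(\pi_Bg)^2$ and
$$\cV_B(g)=\pi(\Var_Bg)\,,\qquad \cE_x(g)=\pi(c_x\Var_xg)\,,\qquad\cE_B=\sum_{x\in B}\cE_x\,.$$
We shall use the Efron--Stein and logarithmic Sobolev inequalities for the product measure $\pi$,
\begin{equation}\label{eqprod}
\Var_Bg\le\sum_{x\in B}\pi_B\Var_xg\,,\qquad \Ent_\pi(g^2)\le C_1\sum_x\cV_x(g)\,.
\end{equation}

For finite sets $S$ and $B$ let $\one_S$ be the indicator of $\{S\subset\eta\}$ and
$$\Phi_g(S,B)=\pi\left(\one_S\,\big(g(\eta\cup B)-g(\eta)\big)^2\right).$$
If $y\in B\setminus S$, neither $\one_S$ nor $g(\eta\cup B)$ depends on the site $y$, so that
\begin{equation}\label{eqvarphi}
\pi(\one_S\Var_yg)\le\Phi_g(S,B)\,.
\end{equation}

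\begin{lemma}\label{lempath}
If $B\subset[S]$, there are a finite set $W$ and a constant $C(S,B)$ such that
$\Phi_g(S,B)\le C(S,B)\,\cE_W(g)$ for all $g$.
\end{lemma}
\begin{proof}
Choose $W=\{w_1,\dots,w_r\}$, disjoint from $S$ and containing $B\setminus S$, with
$c_{w_i}(S\cup\{w_1,\dots,w_{i-1}\})=1$ for all $i$. If $S\subset\eta$, emptying $w_1,\dots,w_r$ in
turn leads from both $\eta$ and $\eta\cup B$ to $\eta\cup W$ by legal moves. Apply the
Cauchy--Schwarz inequality along these two paths. It remains to notice that the law of $\eta\cup B'$
under $\pi$ is at most $q^{-|B'|}\pi$, and that
$\pi\big(c_w(g(\eta\cup\{w\})-g(\eta))^2\big)=\cE_w(g)/q$.
\end{proof}

We also need the finite speed of propagation. Say that $y$ is \emph{reached} from $x$ in time $s$ if
there are sites $x=x_0,x_1,\dots,x_n=y$ with $|x_i-x_{i-1}|\le R$, and rings at $x_1,\dots,x_n$ at
increasing times in $[0,s]$. Two processes with the same clocks and coins can differ only at sites
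reached from an initial discrepancy. The expected number of chains with $n$ steps is at most
$((2R+1)^ds)^n/n!$. Hence, for some $C_0$ and all $m\ge C_0s$,
\begin{equation}\label{eqspeed}
\P(\text{a site at distance at least $m$ from $x$ is reached from $x$ in time $s$})\le e^{-m}.
\end{equation}
Each ring applies a kernel that preserves $\pi$. So if $\eta_0$ has law $\pi$, then $\eta_s$ has law
$\pi$ \emph{conditionally on the ring times}.
\medskip

\textit{(H1) $\Rightarrow$ (H3).} Fix a large $t$ and let $\Lambda=Q_{(C_0+2)t}$. By \eqref{eqspeed}
we may replace $\nu$ by $\nu^\Lambda$, with an error $Ct^de^{-t}$. Let $f_0=d\nu^\Lambda/d\pi$, which
depends only on $\Lambda$. Put $f_u=P_uf_0$, $g_u=\sqrt{f_u}$ and
$$H(u)=\Ent_\pi(f_u)\,,\qquad D(u)=\sum_x\cE_x(g_u)\,,\qquad I(u)=\sum_x\cV_x(g_u)\,.$$
Then $H(0)\le Ct^d$ and $H\le C_1I$. By the classical entropy dissipation inequality,
$H(u)+\int_0^uD$ is non-increasing. By Pinsker's inequality it is enough to show that
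$H(t)\le Ce^{-ct}$.
\smallskip

\emph{Step 1: a coupling.} Let $\eta$ have law $\pi$, and let $\eta'$ be obtained by resampling
$\eta$ in a finite set $B$. Run both with the same clocks and coins. For $s\le u$, $g_u(\eta)$ is the
$\mathbb L^2$ norm of $g_{u-s}(\eta_s)$ with respect to clocks and coins. Jensen's inequality and the
triangle inequality thus give, for $h\ge0$,
\begin{equation}\label{eqcouple}
\pi\big(h\,(g_u-\pi_Bg_u)^2\big)\le
\E\Big(h(\eta)\,\big(g_{u-s}(\eta_s)-g_{u-s}(\eta'_s)\big)^2\Big).
\end{equation}
Take first $h=1$, $B=\{y\}$ and $s=u\le t$. The square vanishes unless $\Lambda$ is reached from $y$,
and it is at most $f_0(\eta_u)+f_0(\eta_u')$. Conditioning on the ring times we get
\begin{equation}\label{eqfar}
\cV_y(g_u)\le2e^{-\mathrm{dist}(y,\Lambda)}\quad\text{ if }\ \mathrm{dist}(y,\Lambda)\ge C_0t\,.
\end{equation}
Since $\cV_y(g_u)\le1$ always, $I(u)\le Ct^d$ for $u\le t$.
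\smallskip

\emph{Step 2: from one scale to the next.} Let $r_j=2^j\lceil(C_0+2)/\kappa\rceil$ and
$$X_j(u)=\sum_x\pi\Big(\one_{x+G_j^c}\,\big(g_u-\pi_{x+Q_{r_j}}g_u\big)^2\Big).$$
Use \eqref{eqcouple} with $h=\one_{G_j^c}$, $B=Q_{r_j}$ and $s=s_j$. Let $\varrho$ be the least
$m\ge r_{j+1}$ such that all sites reached from $B$ in time $s$ lie in $Q_m$. By \eqref{eqspeed},
$\P(\varrho=m)\le|B|e^{-m/2}$ for $m>r_{j+1}$.

Put $\psi_m=(g_{u-s}-\pi_{Q_m}g_{u-s})^2$. On $\{\varrho=m\}$ the configurations $\eta_s$ and
$\eta'_s$ agree outside $Q_m$, so the square in \eqref{eqcouple} is at most
$2\psi_m(\eta_s)+2\psi_m(\eta'_s)$. Reversibility gives
$\E(h(\eta)\psi_m(\eta_s))=\pi(\psi_mP_sh)$. Since $\eta'$ is independent of $h(\eta)$, we also have
$\E(h(\eta)\psi_m(\eta'_s))=\pi(h)\pi(\psi_m)$. We use these identities for $m=r_{j+1}$, and we
condition on the ring times for larger $m$. The right hand side of \eqref{eqcouple} is then at most
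$$2\,\pi\big((P_sh+\pi(h))\,\psi_{r_{j+1}}\big)
+4|B|\sum_{m>r_{j+1}}e^{-m/2}\,\cV_{Q_m}(g_{u-s})\,.$$
Now apply (a), sum over all translates, and use
$\sum_x\cV_{x+Q_m}(g_{u-s})\le|Q_m|\,I(u-s)$. We obtain
\begin{equation}\label{eqrec}
X_j(u)\le2X_{j+1}(u-s_j)+2^{-j}\varepsilon_j\,I(u-s_j)\,,\qquad
\varepsilon_j=C\,2^{(d+1)j}e^{-\kappa2^j},
\end{equation}
where $C$ does not depend on $j_0$. We fix $j_0$ so that
$\sum_{j\ge j_0}\varepsilon_je^{\kappa2^{j-1}}\le1/2$.
\smallskip

\emph{Step 3: the first and the last scale.} By (b), $G_{j_0}$ is covered by finitely many events
$\{S\subset\eta\}$ with $S$ finite and $0\in[S]\setminus S$. Hence \eqref{eqvarphi} and Lemma
\ref{lempath} yield the local Poincar\'e inequality $\pi(\one_{G_{j_0}}\Var_0g)\le C\,\cE_W(g)$ for
some finite $W$. Since $G_{j_0}$ does not depend on the origin,
$$\pi(\one_{G_{j_0}^c}\Var_0g)\le\pi\big(\one_{G_{j_0}^c}(g-\pi_{Q_{r_{j_0}}}g)^2\big).$$
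Summing over translates,
\begin{equation}\label{eqfirst}
I(u)\le C_2D(u)+X_{j_0}(u)\,.
\end{equation}

Let $J$ be the largest integer with $2^J/\kappa\le t/4$, and let $u\in[t/4,t]$. By (a) and (c), each
term of $X_J(u)$ is at most
$$2\,\P_{\nu^\Lambda}(\eta_u\notin x+G_J)+2\pi(G_J^c)\le Ct\,e^{-\kappa2^J}.$$
If $C'$ is large enough, the terms with $|x|>C't$ add up to at most $Ce^{-t/2}$, by \eqref{eqprod}
and \eqref{eqfar}. Hence $2^JX_J(u)\le Ce^{-ct}$.
\smallskip

\emph{Step 4: conclusion.} Let $S_j=s_{j_0}+\dots+s_j$. Then $S_j\le2^{j+1}/\kappa$, and in
particular $S_{J-1}\le t/4$. Iterating \eqref{eqrec} in \eqref{eqfirst} gives, for $u\in[t/2,t]$,
$$I(u)\le C_2D(u)+\sum_{j=j_0}^{J-1}\varepsilon_j\,I(u-S_j)+Ce^{-ct}.$$
Let $\theta=\min(\kappa^2/4,\,1/(2C_1C_2))$, so that $\sum_j\varepsilon_je^{\theta S_j}\le1/2$.
Multiply by $e^{\theta u}$ and integrate over $[t/2,t]$. Using $I\le Ct^d$ on $[0,t/2]$, we find
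$$\int_{t/2}^te^{\theta u}I(u)\,du\le2C_2\int_{t/2}^te^{\theta u}D(u)\,du+Ce^{(\theta-c)t}.$$
Therefore
$$e^{\theta t}H(t)\le e^{\theta t/2}H(0)+\int_{t/2}^te^{\theta u}\big(\theta C_1I(u)-D(u)\big)du
\le Ce^{(\theta-c)t},$$
which proves (H3).
\medskip

\textit{(H2) $\Rightarrow$ (H3) for oriented families.} This is the usual way of exploiting
orientation (compare \cite{CMST,CM}). Order $\Z^d$ by the value of $x\cdot\mathbf n$, breaking ties
lexicographically, and denote this order by $\prec$. Let $\cG_x$ be generated by all the clocks and
by the coins and initial states of the sites $y\prec x$. The trajectories of these sites and the
legal rings at $x$ are $\cG_x$-measurable, while the coins at $x$ are independent of $\cG_x$.

Modify $\eta_t$ by replacing the state of each $x$ with $\tau_x>t$ by an extra independent coin.
Given $\cG_x$ and the extra coins of the sites $y\prec x$, the modified state of $x$ is empty with
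probability $q$. So the modified configuration has law $\pi$, and the distance in (H3) is at most
$\sum_{x\in Q_t}\P_\nu(\tau_x>t)$. \qed

\section{Oriented families.}\label{secor}

We prove the second statement of Theorem \ref{thmmain}. Let $q_*=q\wedge q_0$. We use the sharpness
theorem of Hartarsky \cite[Theorem 1.6]{Har}: \emph{if $\cU$ is oriented and $p>q_c$, then
$\pi^p(0\notin\eta^{(\ell)})$ decays exponentially in $\ell$.}

The first point is that the states seen at several times are dominated by independent variables,
provided each site is counted only once between two of its legal rings.

\begin{lemma}\label{lemdom}
Let $(x_i,t_i)$ be finitely many distinct deterministic points of space-time. Let $\omega_i=1$ if
$x_i$ is occupied at time $t_i$ and has a legal ring in $(t_j,t_i]$ for every $j$ with $x_j=x_i$ and
$t_j<t_i$. Let $\omega_i=0$ otherwise. Under $\P_{\pi^{q_0}}$, the family $(\omega_i)$ is
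stochastically dominated by independent Bernoulli variables of mean $1-q_*$.
\end{lemma}
\begin{proof}
The $\omega_j$ with $x_j\prec x$ are $\cG_x$-measurable. Given $\cG_x$, each $\omega_i$ with $x_i=x$
either vanishes, or reads the initial state of $x$, or reads a coin at $x$. No variable is read
twice. These $\omega_i$ are thus conditionally independent, with means $0$, $1-q_0$ or $1-q$. It
remains to reveal the sites in increasing order.
\end{proof}

\textit{Blocks.} Let $\ell$ be a large integer. Call $z\in\ell\Z^d$ \emph{blocked} in $\eta$ if
$z+Q_\ell\not\subset\eta^{(\ell)}$. This event is increasing in the set of occupied sites, and it
depends only on $B_z=z+Q_{(R+1)\ell}$. Its $\pi^{q_*}$-probability $\delta$ tends to $0$ as
$\ell\to\infty$.

Choose $\alpha>0$ with $x\cdot\mathbf n\le-\alpha$ for all $x\in U\in\cU$, and an integer
$K>\sqrt d\,(3R+4)/\alpha$. A \emph{parent} of $z$ is a point $z'\in\ell\Z^d$ such that
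$$|z'-z|\le(RK+R+2)\,\ell\quad\text{ and }\quad(z'-z)\cdot\mathbf n<-2\sqrt d\,(R+1)\,\ell\,.$$
The number $p$ of parents does not depend on $\ell$. Along a chain of successive parents the cubes
$B_z$ are pairwise disjoint, since their projections on $\mathbf n$ are.

Put $n_0=(K+1)\ell$. We claim that if no parent of $z$ is blocked, then $c_y(\eta^{(n_0)})=1$ for all
$y\in B_z$. Indeed, if $c_y(\eta^{(n)})=0$ with $n\ge1$, then some $y_1\in y+\bigcup_{U\in\cU}U$ is
not in $\eta^{(n)}$, and so $c_{y_1}(\eta^{(n-1)})=0$. Starting from $n=n_0$ and repeating this
$K\ell$ times, we reach a site $y'\notin\eta^{(\ell)}$ with $|y'-y|\le RK\ell$ and
$(y'-y)\cdot\mathbf n\le-\alpha K\ell$. Any $z'\in\ell\Z^d$ with $|z'-y'|\le\ell$ is then a blocked
parent of $z$.

Say that $z$ is \emph{refreshed} during a time interval if every site of $B_z$ has a legal ring in
it. From any configuration in which no parent of $z$ is blocked, $z$ is refreshed within one unit of
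time with probability at least some $\rho=\rho(\ell)>0$. To see this, cut the unit interval into
$n_0+1$ pieces. It suffices that every site of $B_z+Q_{R(n_0+1)}$ rings in each piece and that all
these coins show ``empty''.
\medskip

\textit{A stack.} Let $M$ be a large integer. The $n$-th window is $(nM,(n+1)M]$, and its
\emph{test times} are $nM,nM+1,\dots,(n+1)M-1$. We maintain a stack of points of $\ell\Z^d$, which
initially contains only $0$. If $z$ is on top at the beginning of a window, we perform the first of
the following operations that applies.
\begin{itemize}
\item \emph{Pop:} if $z$ is refreshed during the window, remove it.
\item \emph{Push:} if some parent of $z$ is blocked at $M/(2p)$ test times or more, put the first
such parent on top.
\item \emph{Miss:} leave the stack unchanged.
\end{itemize}
On $\{\tau_0>NM\}$ the bottom element is not removed during the first $N$ windows, so there are no
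more pops than pushes. There are thus at least $N/4$ pushes or at least $N/4$ misses. The number of
possible histories is at most $(p+2)^N$. Fix one of them; it determines the stack in each window.

In a miss, there are more than $M/2$ test times at which no parent of the top element is blocked, and
none of them is followed by a refresh. By the Markov property, a history with $m$ misses has
probability at most $(1-\rho)^{mM/2}$.

Suppose now that the history has $m$ pushes, of points $z_1,\dots,z_m$ in this order. If $j<i$ and
$B_{z_j}$ meets $B_{z_i}$, then the element added by the $j$-th push is no longer in the stack at the
$i$-th push. It has therefore been refreshed in a window lying strictly between the two pushes.
Choose a test time $t_i$ in the window of each push, and apply Lemma \ref{lemdom} to the points
$(y,t_i)$, $y\in B_{z_i}$. When our history occurs, the variables $\omega$ are exactly the occupation
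variables at these points. Hence
$$\P(\text{the history occurs and $z_i$ is blocked at time $t_i$ for all $i$})\le\delta^m.$$
When the history occurs, at least $(M/2p)^m$ of the $M^m$ choices of $(t_i)$ realize this event. So
the history has probability at most $(2p\delta)^m$.

Altogether, as soon as $2p\delta\le1$,
$$\P_{\pi^{q_0}}(\tau_0>NM)\le(p+2)^N\max\left((2p\delta)^{N/4},\,(1-\rho)^{MN/8}\right).$$
Choosing first $\ell$ and then $M$ large, this is at most $2^{-N}$. By translation invariance (H2)
follows. \qed

\section{A local deviation inequality.}\label{secdev}

Without orientation Lemma \ref{lemdom} is lost, and we rely on reversibility instead. In this section
$\cU$ is arbitrary. For a probability measure $\mu$ and a finite set $\Delta$, let $f_\Delta$ be the
density with respect to $\pi$ of the marginal of $\mu$ on $\Delta$, and
$$H_\Delta(\mu)=\pi(f_\Delta\log f_\Delta)\,,\qquad
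D_\Delta(\mu)=\sum_{x\,;\ x+Q_R\subset\Delta}\cE_x\big(\sqrt{f_\Delta}\big)\,.$$
Recall that $H_\Delta$ is non-decreasing in $\Delta$, superadditive over disjoint sets, and at most
$C|\Delta|$. If $\Delta=x+Q_r$ we write $\Delta^+=x+Q_{2r}$.

As in \cite{CGZ}, everything rests on a quantity of the form $-\cL F/F$. We build $F$ from the
marginals on nested cubes. The use of nested cubes to control the entropy flux is due to Holley and
Stroock \cite{HS} and to Fritz \cite{Fri}. It was applied to stationary measures of KCM in \cite{MST}.

\begin{lemma}\label{lemF}
Let $\Delta=Q_r$ with $r\ge2R$, $n=\lfloor r/R\rfloor$ and $\Lambda_k=Q_{r+(k-1)R}$ for
$1\le k\le n$. If $\mu$ charges every cylinder, then $F=\prod_{k=1}^nf_{\Lambda_k}^{1/(4n)}$ satisfies
$$\mu\left(\frac{\cL F}{F}\right)\le-\frac12\,D_\Delta(\mu)+C\,r^{d-2}\log r\,.$$
\end{lemma}
\begin{proof}
Let $\eta^x$ be $\eta$ flipped at $x$, and let $\lambda_x(\eta)$ be the rate of this flip. Fix
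$x\in\Lambda_n$. Put $\theta=1/(2n)$, $h_k=\log(f_{\Lambda_k}(\eta^x)/f_{\Lambda_k}(\eta))$ and
$h_0=0$. Let $k_x$ be the largest $k$ with $x+Q_R\not\subset\Lambda_k$, and $k_x=0$ if there is none.
Then $h_k=0$ for $k<k_x$. By convexity of the exponential,
\begin{equation}\label{eqconv}
\frac{F(\eta^x)}{F(\eta)}-1\le\theta\sum_{k>k_x}\big(e^{h_k/2}-1\big)
+\frac12\big(e^{\theta h_{k_x}}-1\big).
\end{equation}
For $k\ge\max(k_x,1)$ and $\sigma\subset\Lambda_k$ let
$m_k(\sigma)=\mu(\lambda_x\one_{\eta\cap\Lambda_k=\sigma})$, and
$$\delta_k=\sum_{\{\sigma,\sigma^x\}}\Big(\sqrt{m_k(\sigma)}-\sqrt{m_k(\sigma^x)}\Big)^2,$$
the sum being over unordered pairs. Then $\delta_k\le1$, and $\delta_k$ is non-decreasing in $k$ by
Minkowski's inequality. For $k>k_x$ the rate $\lambda_x$ depends only on $\Lambda_k$, and detailed
balance gives
$$\mu\big(\lambda_x(e^{h_k/2}-1)\big)=-\delta_k=-\cE_x\big(\sqrt{f_{\Lambda_k}}\big).$$
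A site with $k_x=0$ thus contributes at most $-\frac12\cE_x(\sqrt{f_\Delta})$ to $\mu(\cL F/F)$.

Let now $k=k_x\ge1$. Order each pair so that $h=h_k(\sigma)\ge0$, and write $m=m_k(\sigma)$,
$m'=m_k(\sigma^x)$. Since $\lambda_x\le\pi(\sigma^x)/\pi(\sigma)$ on $\{\eta\cap\Lambda_k=\sigma\}$,
we have $me^h\le\mu(\eta\cap\Lambda_k=\sigma^x)$. Hence $\sum mh^2\le\sum me^h\le1$, and
\begin{align*}
\mu\big(\lambda_x(e^{\theta h_k}-1)\big)
&=\sum\Big(m\,(2\cosh(\theta h)-2)+(m-m')(1-e^{-\theta h})\Big)\\
&\le\theta^2\sum me^h+2\theta\sum\big|\sqrt m-\sqrt{m'}\big|\,\sqrt m\,h
\ \le\ \theta^2+2\theta\sqrt{\delta_k}\,.
\end{align*}
By \eqref{eqconv} the contribution of $x$ is at most
$$\theta\Big(-(n-k)\delta_k+\sqrt{\delta_k}+\frac\theta2\Big)\le\frac{2\theta}{n-k+1}\,.$$
For each $k\ge1$ there are at most $Cr^{d-1}$ sites with $k_x=k$. Summing over $k$ ends the proof.
\end{proof}

\begin{proposition}\label{propdev}
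Let $\nu$ be any initial law and $E$ any event for the trajectory, with $\P_\nu(E)=e^{-K}>0$. Let
$\mu_u$ be the law of $\eta_u$ conditionally on $E$. Let $\Delta_1,\dots,\Delta_m$ be cubes of radius
$r\ge2R$ such that the $\Delta_i^+$ are disjoint, and let $0\le s\le t_i$. Then
$$\sum_i\Big(H_{\Delta_i}(\mu_{t_i})+2\int_s^{t_i}D_{\Delta_i}(\mu_u)\,du\Big)
\le4K+\sum_i\Big(H_{\Delta_i^+}(\mu_s)+C(t_i-s)\,r^{d-2}\log r\Big).$$
\end{proposition}
\begin{proof}
Let $\mathbb Q=(1-\varepsilon)\P_\nu(\cdot\,|E)+\varepsilon\P_\pi$, and let $\tilde\mu_u$ be its
marginal at time $u$. Cylinder probabilities under $\tilde\mu_u$ are bounded away from $0$. They are
Lipschitz in $u$, because $\P_\nu(\cdot\,|E)\le e^K\P_\nu$. Let $F_{i,u}$ be the function of Lemma
\ref{lemF} for $\Delta_i$ and $\tilde\mu_u$, and
$$Z_i=\frac{F_{i,t_i}(\eta_{t_i})}{F_{i,s}(\eta_s)}\,
\exp\left(-\int_s^{t_i}\frac{(\partial_u+\cL)F_{i,u}}{F_{i,u}}(\eta_u)\,du\right).$$
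The $Z_i$ are the terminal values of bounded martingales of finite variation, with no common jumps.
So $Z=\prod_iZ_i$ has mean $1$ under both $\P_\nu$ and $\P_\pi$. By Jensen's inequality
$\E_\nu(\log Z\,|E)\le K$ and $\E_\pi(\log Z)\le0$, whence $\E_{\mathbb Q}(\log Z)\le K$.

On the other hand $\tilde\mu_u(\partial_u\log F_{i,u})=0$ for almost all $u$, since each marginal has
constant total mass. Moreover $4\tilde\mu_u(\log F_{i,u})$ lies between $H_{\Delta_i}(\tilde\mu_u)$
and $H_{\Delta_i^+}(\tilde\mu_u)$. Lemma \ref{lemF} thus gives the inequality for $\tilde\mu$, and we
let $\varepsilon\to0$.
\end{proof}

The exponent $d-2$ is what matters. Holding back an interface should cost $r^{d-1}$ per unit of time,
which is more than the rest of the system can supply.

\section{Spreading families.}\label{secspread}

We prove the third statement of Theorem \ref{thmmain}. Since $\cU$ is spreading, there is a cube
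$A=Q_a$ whose closure contains a cube of radius $a+3$. So there is $v\in\Z^d$ with $|v|\ge2$ and
$v+Q_{a+1}\subset[A]$. By induction
\begin{equation}\label{eqcone}
nv+Q_{a+n}\subset[A]\quad\text{ for all }n\ge1\,.
\end{equation}
Every point of $nv+Q_n$ has norm at least $n$. We say that $x$ is a \emph{seed} of $\eta$ if
$x+A\subset\eta$.

\subsection{Local Poincar\'e inequalities}

The next lemma is a functional form of the bisection argument for the East model (\cite{CDG}).

\begin{lemma}\label{lembis}
There is $\beta$ such that, for $n>a$ and $y-x\in nv+Q_n$,
$$\pi(\one_{x+A}\Var_yg)\le Cn^\beta\,\cE_{x+Q_{Cn}}(g)\,.$$
\end{lemma}
\begin{proof}
Let $X,Y,Z$ be translates of $A$. We have
\begin{align*}
g(\eta\cup Y)-g(\eta)={}&\big(g(\eta\cup Z)-g(\eta)\big)
+\big(g(\eta\cup Z\cup Y)-g(\eta\cup Z)\big)\\
&-\big(g(\eta\cup Y\cup Z)-g(\eta\cup Y)\big).
\end{align*}
The laws of $\eta\cup Z$ and $\eta\cup Y$ are at most $q^{-|A|}\pi$. Therefore
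$$\Phi_g(X,Y)\le6q^{-|A|}\big(\Phi_g(X,Z)+\Phi_g(Z,Y)\big).$$
Join $x$ to $y$ by $x_0,\dots,x_n$ with steps in $v+Q_1$. After $\lceil\log_2n\rceil$ bisections,
$$\Phi_g(x+A,y+A)\le\big(6q^{-|A|}\big)^{\lceil\log_2n\rceil}\sum_{i<n}\Phi_g(x_i+A,x_{i+1}+A)\,.$$
We conclude with Lemma \ref{lempath} and \eqref{eqvarphi}, since $y\notin x+A$.
\end{proof}

Let $\gamma$ be an integer to be fixed in the next proof. For a large integer $\ell$ put
$$L=\ell^\gamma,\qquad T=L^{3/2},\qquad V=32Lv\,.$$
Until $\ell$ is fixed, constants do not depend on it. A point $x$ is \emph{rich} if $x+Q_L$ contains
at least $\frac12q^{|A|}|Q_L|$ seeds, and \emph{poor} otherwise. By the bounded differences
inequality $\pi(x\text{ is poor})\le e^{-cL^d}$. Hence
\begin{equation}\label{eqpoor}
\mu(x\text{ is poor})=1\quad\Longrightarrow\quad H_{x+Q_{2L}}(\mu)\ge cL^d.
\end{equation}

\begin{lemma}\label{lemstatic}
There is an integer $b$ such that, for $\ell$ large and every probability measure $\mu$,
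$$H_{V+Q_{6L}}(\mu)\le CL^{5/4}D_{Q_{bL}}(\mu)+CL^d\,\mu(0\text{ is poor})+C\,.$$
\end{lemma}
\begin{proof}
Choose $b$ so that all sites used below lie in $Q_{bL-R}$. Let $g=\sqrt{f_{Q_{bL}}}$ and
$D=D_{Q_{bL}}(\mu)$. Let $\chi_x$ be the indicator that $x+Q_\ell$ contains a seed. It depends only
on $x+Q_{2\ell}$, and $\pi(1-\chi_x)\le e^{-c\ell}$.

Let $y-x\in4\ell v+Q_\ell$ and $B=y+Q_{2\ell}$. Then $B$ is disjoint from $x+Q_{2\ell}$, and
$w-x'\in4\ell v+Q_{4\ell}$ for all $w\in B$ and $x'\in x+Q_\ell$. With $\beta'=\beta+2d$, Lemma
\ref{lembis} and \eqref{eqprod} give
\begin{equation}\label{eqlocP}
\pi(\chi_x\Var_Bg)\le\sum_{w\in B}\pi(\chi_x\Var_wg)\le C\ell^{\beta'}\cE_{x+Q_{C\ell}}(g)\,.
\end{equation}
Writing $g^2\le2(g-\pi_Bg)^2+2(\pi_Bg)^2$ we deduce
\begin{equation}\label{eqstep}
\mu\big(\chi_x(1-\chi_y)\big)\le C\ell^{\beta'}\cE_{x+Q_{C\ell}}(g)+2e^{-c\ell}.
\end{equation}

Fix $\gamma\ge4(\beta'+d)$. Any $z\in V+Q_{8L}$ is a sum of $8L/\ell$ elements of $4\ell v+Q_\ell$.
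Let $z_i$ be the partial sums. Then
$\chi_x(1-\chi_{x+z})\le\sum_i\chi_{x+z_i}(1-\chi_{x+z_{i+1}})$, so that by \eqref{eqstep}
$$\sum_{x\in Q_L}\mu\big(\chi_x(1-\chi_{x+z})\big)
\le CL\big(\ell^{\beta'+d}D+L^de^{-c\ell}\big)\le CL^{5/4}D+C\,.$$
If $0$ is rich then $\sum_{x\in Q_L}\chi_x\ge cL^d$. Averaging over $z$ we obtain
\begin{equation}\label{eqholes}
\sum_{y\in V+Q_{7L}}\mu(1-\chi_y)\le CL^d\mu(0\text{ is poor})+CL^{5/4}D+C\,.
\end{equation}

Finally let $w\in V+Q_{6L}$ and $y=w-4\ell v$, which belongs to $V+Q_{7L}$. As $\chi_y$ does not
depend on the site $w$, \eqref{eqlocP} gives
$$\cV_w(g)\le C\ell^{\beta'}\cE_{y+Q_{C\ell}}(g)+\mu(1-\chi_y)\,.$$
By Minkowski's inequality $\cV_w(\sqrt{f_{V+Q_{6L}}})\le\cV_w(g)$. Sum over $w$, and use
\eqref{eqholes} and the logarithmic Sobolev inequality \eqref{eqprod}.
\end{proof}

\subsection{A contour lemma}

We need a variant of the Peierls argument for oriented percolation (see \cite{Dur}) which uses no
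independence. Let each site $(i,n)$, $1\le i\le k$, $0\le n\le N$, be \emph{good} or \emph{bad} at
random, and let $\cI\subset\{1,\dots,k\}$ be deterministic. The \emph{predecessors} of $(i,n)$ are the
sites $(i',n-1)$ with $|i'-i|\le1$. A bad site $(i,n)$ is a \emph{fault} if it has a good
predecessor, or if $n=0$ and $i\in\cI$.

\begin{lemma}\label{lemcontour}
There is a universal $\varepsilon>0$ with the following property. Suppose that $N\ge18k$ and that
$\P(\text{all sites of $S$ are faults})\le\varepsilon^{|S|}$ for every set $S$. Then
$$\P(\text{row $N$ has at most $k/2$ good sites})\le(N+2)\,2^{-k}+2^{-|\cI|}.$$
\end{lemma}
\begin{proof}
We may assume $\cI\ne\emptyset$. Draw the sites as unit squares, and add a good row $-1$ and a bad
row $N+1$. Orient each edge between a good and a bad square so that the bad one is on its left. At
interior vertices the in-degree equals the out-degree, while the left side of the rectangle emits one
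more edge than it receives. So there is a self-avoiding oriented path $\Gamma$ from the left side to
the right side.

Call \emph{floor} edges those between rows $-1$ and $0$, and \emph{ceiling} edges those between rows
$N$ and $N+1$. A floor edge is \emph{idle} if its column is not in $\cI$. The square above an
eastward edge is a fault, unless the edge is idle or on the ceiling. For two consecutive vertical
edges, the upper of the two adjacent bad squares is a fault. Each fault is obtained in this way at
most three times, and it lies on the left of an edge of $\Gamma$.

Consider a subpath which does not end to the west of its starting point. Let it have $n_E$ eastward
edges and $n_P$ pairs of consecutive vertical edges. It has at most $2n_E$ horizontal edges, hence at
most $2n_E+1$ vertical runs, so that
\begin{equation}\label{eqlength}
\text{its length is at most }4n_E+n_P+1\,.
\end{equation}
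Let $\phi$ be the number of faults on the left of $\Gamma$. At most $2k$ edges lie on the floor or
the ceiling, so \eqref{eqlength} gives $|\Gamma|\le12\phi+9k$. Assume now that row $N$ has at most
$k/2$ good sites.

\emph{First case: $|\Gamma|\ge18k$, or $\Gamma$ has no floor edge.} If $|\Gamma|\ge18k$ then
$\phi\ge|\Gamma|/24$. Otherwise note that every column is crossed eastwards, and at most $k/2$ of
them on the ceiling. Thus $\phi\ge k/2\ge|\Gamma|/36$. Summing over the path and over the set of its
faults, this case has probability at most $(N+2)\sum_{l\ge k}8^l\varepsilon^{l/36}$.

\emph{Second case: $|\Gamma|<18k$ and $\Gamma$ has a floor edge.} Then $\Gamma$ has no ceiling edge.
By planarity it visits the floor from left to right. Deleting the idle edges therefore cuts $\Gamma$
into pieces which touch the floor and to which \eqref{eqlength} applies. For each $i\in\cI$ select a
piece crossing column $i$ eastwards. Let $l\ge|\cI|$ be the total length of the distinct selected
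pieces. Each of them has length at most $5(n_E+n_P)$, so together they carry at least $l/15$ faults.

To count these families, attach each piece to the least $i$ that selects it. There are at most $4^l$
ways of distributing the length $l$ among the elements of $\cI$. There are at most $32^{l'}$ paths of
length $l'$ which meet the floor and cross a given column. This case thus has probability at most
$\sum_{l\ge|\cI|}256^l\varepsilon^{l/15}$. The lemma follows for $\varepsilon$ small.
\end{proof}

\subsection{The return of seeds}

Let $\cN_{x,k}(\eta)$ be the number of $i\in\{1,\dots,k\}$ such that $x+iLe_1+Q_L$ contains a seed.
Put $z_*=5Lv$ and $\mathcal T_n=[1+nT,\,1+(n+1)T]$. Comparisons with oriented percolation were used
for $q$ close to $1$ in \cite{MV,Mar2,HT}. Here the block estimate comes from Proposition
\ref{propdev}, and it holds for every $q$.

\begin{proposition}\label{propreturn}
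One can fix $\ell$ and $c>0$ such that, for all $k\ge1$, $N\ge18k$, $t\in\mathcal T_N$,
$y-x\in z_*+NV+Q_{NL}$ and every configuration $\eta$,
$$\P_\eta\big(\cN_{y,k}(\eta_t)\le k/2\big)\le(N+2)\,2^{-k}+e^{-c\,\cN_{x,k}(\eta)}.$$
\end{proposition}
\begin{proof}
Choose $x_0=x+z_*,\,x_1,\dots,x_N=y$ with $x_{n+1}-x_n\in V+Q_L$. Attach to the site $(i,n)$ the
point $x_n+iLe_1$. For $n<N$, call $(i,n)$ good if this point is poor for a total time at most $1$
during $\mathcal T_n$. Call $(i,N)$ good if its point is rich at time $t$. Then $\cN_{y,k}(\eta_t)$
is at least the number of good sites in row $N$.
\smallskip

\emph{Step 1: the set $\cI$.} By \eqref{eqcone} there is a set $W=\{w_1,\dots,w_r\}$, disjoint from
$A$ and containing $z_*+Q_{5L}$, such that $c_{w_j}(A\cup\{w_1,\dots,w_{j-1}\})=1$ for all $j$. For
each index $i$ counted by $\cN_{x,k}(\eta)$ pick a seed $p_i\in x+iLe_1+Q_L$. Keep a fraction at
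least $c(\ell)>0$ of these indices, in such a way that the sets $p_i+(A\cup W)$ are disjoint.

A kept index $i$ is put in $\cI$ if the following occurs during $[0,1]$. The rings in
$p_i+(A\cup W)$ take place exactly at $p_i+w_1,\dots,p_i+w_r,p_i+w_r,\dots,p_i+w_1$, in this order,
and the first $r$ coins show ``empty''. These events are independent and have the same probability
$\rho(\ell)>0$. Hence
\begin{equation}\label{eqI}
\E\big(2^{-|\cI|}\big)\le e^{-c'(\ell)\,\cN_{x,k}(\eta)}.
\end{equation}
For $i\in\cI$ all these rings are legal, and the state of $p_i+W$ at time $1$ is given by the last
$r$ coins. So, conditionally on $\cI$, the configuration $\eta_1$ has law $\pi$ on
$\bigcup_{i\in\cI}(x_0+iLe_1+Q_{4L})$. From now on we condition on $\cI$, and we check the hypothesis
of Lemma \ref{lemcontour}.
\smallskip

\emph{Step 2: faults in a row $n\ge1$.} Take $m$ sites of row $n$ whose columns are at mutual
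distances at least $4b+20$, and one predecessor for each. Let $y_1,\dots,y_m$ and $y'_1,\dots,y'_m$
be the corresponding points, so that $y_i-y_i'\in V+Q_{2L}$. Let $t_1,\dots,t_m\in\mathcal T_n$. Let
$E$ be the event that the $m$ predecessors are good and that each $y_i$ is poor at time $t_i$. Start
the process from an arbitrary configuration at the beginning of $\mathcal T_{n-1}$. We claim that,
for $\ell$ large,
\begin{equation}\label{eqfault}
\P(E)\le e^{-cmL^d}.
\end{equation}

Write $\P(E)=e^{-K}$, and let $\mu_u$ be the conditional laws. Proposition \ref{propdev} for the
cubes $y_i'+Q_{bL}$ gives
$$\sum_i\int_{\mathcal T_{n-1}}D_{y'_i+Q_{bL}}(\mu_u)\,du\le2K+CmL^d.$$
By definition of $E$ we have $\int_{\mathcal T_{n-1}}\mu_u(y_i'\text{ is poor})\,du\le1$. Moreover
$y_i+Q_{4L}\subset y_i'+V+Q_{6L}$. Averaging Lemma \ref{lemstatic} over $\mathcal T_{n-1}$, whose
length is $L^{3/2}$, we find a time $s\in\mathcal T_{n-1}$ such that
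\begin{equation}\label{eqsmall}
\sum_iH_{y_i+Q_{4L}}(\mu_s)\le CL^{-1/4}\,(K+mL^d)\,.
\end{equation}
Now apply Proposition \ref{propdev} to the cubes $y_i+Q_{2L}$, between the times $s$ and $t_i$.
Together with \eqref{eqpoor} it yields
\begin{equation}\label{eqsecond}
cmL^d\le4K+\sum_iH_{y_i+Q_{4L}}(\mu_s)+CmL^{d-1/2}\log L\,.
\end{equation}
The claim follows from \eqref{eqsmall} and \eqref{eqsecond}.

If $n<N$, the indicator that a site of row $n$ is bad is at most
$\int_{\mathcal T_n}\one(\text{its point is poor at time }u)\,du$. If $n=N$ we simply take $t_i=t$.
Summing over the choice of predecessors, the $m$ sites are all faults with probability at most
$(3Te^{-cL^d})^m$, conditionally on the past of $\mathcal T_{n-1}$.
\smallskip

\emph{Step 3: faults in row $0$.} Take $m$ sites of row $0$ with columns in $\cI$, separated as
before. Let $E$ be the event that their points $y_i$ are poor at given times $t_i\in\mathcal T_0$. By
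Step 1, $\mu_1\le e^K\pi$ on $\bigcup_i(y_i+Q_{4L})$. By superadditivity
$\sum_iH_{y_i+Q_{4L}}(\mu_1)\le K$. Using this in \eqref{eqsecond} with $s=1$ gives \eqref{eqfault}
again, and hence the same bound as in Step 2.
\smallskip

\emph{Step 4.} Any set $S$ of sites has a subset of size at least $|S|/(8b+40)$ whose rows have the
same parity and whose columns are congruent modulo $4b+20$. The faults of row $n$ depend only on the
trajectory during $\mathcal T_{n-1}\cup\mathcal T_n$. By the Markov property,
$$\P(\text{all sites of $S$ are faults}\,|\,\cI)\le\big(3Te^{-cL^d}\big)^{|S|/(8b+40)}.$$
We fix $\ell$ so large that this is at most $\varepsilon^{|S|}$. Lemma \ref{lemcontour} and
\eqref{eqI} complete the proof.
\end{proof}

\subsection{The Lyapunov condition}

Constants may now depend on $\ell$, but not on $j_0$. Put $n=(2^{j_0}+1)L$ and, for $j\ge j_0$,
\begin{gather*}
x_{j_0}=-nv\,,\qquad x_{j+1}=x_j-z_*-18\cdot2^jV\,,\\
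s_j=1+18\cdot2^jT\,,\qquad G_j=\big\{\cN_{x_j,2^j}>2^{j-1}\big\}.
\end{gather*}
Then $s_j\le C2^j$, and $G_j$ depends only on $Q_{C2^j}$.

The seeds counted in $G_{j_0}$ lie in $-nv+Q_n$. For any point $p$ of this cube we have
$0\in[p+A]$ by \eqref{eqcone}, and $0\notin p+A$ because $|p|\ge n>a$. This is (b).

Write $k=2^j$. Let $\nu'$ be $\pi$ or one of the $\nu^\Lambda$; it dominates $\pi^{q\wedge q_0}$.
Under the latter measure the events ``$x+iLe_1$ is a seed'' are independent and have a fixed positive
probability. Since $\cN_{x,k}$ is increasing, $\nu'(e^{-c\,\cN_{x,k}})\le e^{-c'k}$ for all $x$.
Proposition \ref{propreturn} with $N=\lfloor(u-1)/T\rfloor$ now gives
$$\P_{\nu'}(\eta_u\notin x+G_j)\le u\,e^{-c''k}\quad\text{ for all $x$ and all }u\ge s_j\,.$$
This is (c). Taking $\nu'=\pi$ and $u=s_j$ also bounds $\pi(G_j^c)$.

Finally let $\eta\in G_{j+1}$. One of the two points $x\in\{x_{j+1},\,x_{j+1}+kLe_1\}$ satisfies
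$\cN_{x,k}(\eta)>k/2$. For both of them $x_j-x\in z_*+18kV+Q_{18kL}$. By Proposition
\ref{propreturn},
$$\P_\eta(\eta_{s_j}\notin G_j)\le(18k+2)\,2^{-k}+e^{-ck/2}.$$
So (a) holds for $\kappa$ small and $j_0$ large. The proof of Theorem \ref{thmmain} is complete. \qed

\section{Models on the line and other examples.}\label{secex}

\begin{corollary}
Let $d=1$ and let $\cU$ be any update family. Either $q_c=1$, or $q_c=0$ and (H3) holds for all
$q\in(0,1)$ and $\nu=\pi^{q_0}$, $q_0\in(0,1]$. The quench conjecture is thus true in dimension one.
\end{corollary}
\begin{proof}
Suppose that some $U\in\cU$ lies on one side of the origin. The closure of $Q_R$ then contains a
half-line. So $\cU$ is spreading, $q_c=0$, and Theorem \ref{thmmain} applies.

Otherwise every $U\in\cU$ has sites on both sides of the origin. In an occupied interval of $2R$
sites, each site has its $R$ nearest neighbours on one side occupied. Such an interval is never
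emptied, so $q_c=1$.
\end{proof}

The North-East model of \cite{KL} is the oriented family $\cU=\{\{e_1,e_2\}\}$ on $\Z^2$. Its
threshold is $q_c=1-p_c$, where $p_c$ is the critical parameter of oriented site percolation. Here no
finite set of vacancies has an infinite closure.

\begin{corollary}
For the North-East model with $q\in(1-p_c,1)$ and $\nu=\pi^{q_0}$, $q_0\in(1-p_c,1]$, both (H2) and
(H3) hold.
\end{corollary}

\begin{remark}
Every non-cooperative family, that is, one for which some finite set has closure $\Z^d$, is
spreading. The class is larger than this. Consider on $\Z^2$
$$\cU=\big\{\{-e_1,-2e_1\},\ \{-e_2,-2e_2\},\ \{e_1,e_2,-e_1-e_2\}\big\}.$$
It is not oriented, because of the third rule. The half-planes $\{x_1\ge m\}$ are equal to their
closures, so no finite set empties the lattice. But the closure of $\{0,1\}^2$ contains a quadrant,
and Theorem \ref{thmmain} gives exponential convergence after every quench.
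\end{remark}

\begin{thebibliography}{99}

\bibitem{BCMRT} O.~Blondel, N.~Cancrini, F.~Martinelli, C.~Roberto and C.~Toninelli.
Fredrickson--Andersen one spin facilitated model out of equilibrium.
\emph{Markov Process. Related Fields} 19, 2013.

\bibitem{CMRT} N.~Cancrini, F.~Martinelli, C.~Roberto and C.~Toninelli.
Kinetically constrained spin models. \emph{Probab. Theory Related Fields} 140, 2008.

\bibitem{CMST} N.~Cancrini, F.~Martinelli, R.~Schonmann and C.~Toninelli.
Facilitated oriented spin models: some non equilibrium results. \emph{J. Stat. Phys.} 138, 2010.

\bibitem{CGZ} P.~Cattiaux, A.~Guillin and P.-A.~Zitt.
Poincar\'e inequalities and hitting times. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 49, 2013.

\bibitem{Chl} P.~Chleboun.
Linear time mixing and pre-cutoff for oriented kinetically constrained models. arXiv:2609.30585, 2026.

\bibitem{CM} P.~Chleboun and F.~Martinelli.
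Mixing time bounds for oriented kinetically constrained spin models.
\emph{Electron. Commun. Probab.} 18, 2013.

\bibitem{CDG} F.~Chung, P.~Diaconis and R.~Graham.
Combinatorics for the East model. \emph{Adv. in Appl. Math.} 27, 2001.

\bibitem{NE} \emph{Cutoff and a limit shape for the North-East model in the open ergodic regime.}
Preprint, arXiv:2612.15842, 2026.

\bibitem{Dur} R.~Durrett. Oriented percolation in two dimensions. \emph{Ann. Probab.} 12, 1984.

\bibitem{Fri} J.~Fritz.
On the diffusive nature of entropy flow in infinite systems: remarks to a paper by
Guo--Papanicolaou--Varadhan. \emph{Comm. Math. Phys.} 133, 1990.

\bibitem{Har} I.~Hartarsky.
Bootstrap percolation, probabilistic cellular automata and sharpness. \emph{J. Stat. Phys.} 187, 2022.

\bibitem{Book} I.~Hartarsky and C.~Toninelli.
\emph{Kinetically constrained models.} arXiv:2412.13634.

\bibitem{HT} I.~Hartarsky and F.~L.~Toninelli.
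Kinetically constrained models out of equilibrium. \emph{Probab. Math. Phys.} 5, 2024.
arXiv:2212.08437.

\bibitem{HS} R.~Holley and D.~Stroock.
In one and two dimensions, every stationary measure for a stochastic Ising model is a Gibbs state.
\emph{Comm. Math. Phys.} 55, 1977.

\bibitem{KL} G.~Kordzakhia and S.~Lalley.
Ergodicity and mixing properties of the northeast model. \emph{J. Appl. Probab.} 43, 2006.

\bibitem{Mar1} L.~Mar\^ech\'e.
Exponential convergence to equilibrium for the $d$-dimensional East model.
\emph{Electron. Commun. Probab.} 24, 2019.

\bibitem{Mar2} L.~Mar\^ech\'e.
Exponential convergence to equilibrium in supercritical kinetically constrained models at high
temperature. arXiv:1907.05844.

\bibitem{MST} F.~Martinelli, A.~Shapira and C.~Toninelli.
Long time behaviour of one facilitated kinetically constrained models: results and open problems.
arXiv:2510.20461, 2025.

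\bibitem{MV} T.~Mountford and G.~Valle.
Exponential convergence for the Fredrickson--Andersen one-spin facilitated model.
\emph{J. Theoret. Probab.} 32, 2019.

\end{thebibliography}
\end{document}
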